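\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hdim}{\dim_{\mathsf H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{defn}[thm]{Definition}

\begin{document}

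\title[Exponential separation and Lebesgue measure]{Exponential separation and the Lebesgue measure of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a self-similar set on the line of similarity dimension larger than one has positive Lebesgue measure if its cylinders are exponentially separated at all generations, or just at a positive proportion of the dyadic ones. This is an analogue for Lebesgue measure of Hochman's theorem on dimension. It applies to a single system, which need not be homogeneous or algebraic. As an application, a planar self-similar set of dimension larger than one, generated by rational homotheties, satisfies the conclusions of Marstrand's projection and slicing theorems in every direction of irrational, non-Liouville slope. The corresponding statement for measures is false: we give an exponentially separated example in which every self-similar measure is singular. We prove instead that super-critical homogeneous self-similar measures are nearly uniform at all small scales around a typical point, and that this suffices for a version of the gap lemma.
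\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

When does a self-similar subset of the line have positive length? If the contraction ratios add up to less than $1$, it does not. If they add up to more than $1$, the pieces of the set must overlap, and one expects positive length unless the overlaps are degenerate in some way.

The corresponding expectation for Hausdorff dimension has been confirmed. Hochman \cite{Hochman} proved that the dimension is $1$ whenever distinct cylinders are exponentially separated. Very recently it was shown that the absence of exact overlaps is enough \cite{OpenAI,KKexact}.

Results on Lebesgue measure are of two kinds. Those of the first kind concern parametrized families. Solomyak \cite{Solomyak} treated almost every Bernoulli convolution, and Shmerkin \cite{Shmerkin14} reduced the exceptional set to dimension zero. Shmerkin and Solomyak \cite{ShSo} obtained exceptional sets of co-dimension at least one for general homogeneous families, projections and convolutions; see also \cite{SSS,Shmerkin19}. These theorems cover the whole super-critical range. However, the later ones require power decay of a Fourier transform, which comes from the Erd\H{o}s--Kahane argument and can rarely be checked for a given parameter. Results of the second kind concern individual systems \cite{Garsia,Varju,Kittle,KKac,KKLp}. They require a special arithmetic structure, or an entropy much larger than the Lyapunov exponent.

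In this article we show that a separation condition of Hochman's type implies positive Lebesgue measure in the whole super-critical range. The works just cited obtain positive measure by proving that a self-similar measure is absolutely continuous. This route is not available to us, because under our hypotheses all the self-similar measures may be singular.

We first fix some terminology. An \emph{iterated function system (IFS)} on $\R$ is a tuple $\cI=(f_1,\ldots,f_m)$, $m\ge 2$, of maps $f_i(x)=r_ix+a_i$ with $0<|r_i|<1$. Its \emph{attractor} is the nonempty compact set $A$ with $A=\bigcup_i f_i(A)$. Its \emph{similarity dimension} is the number $s$ with $\sum_i|r_i|^s=1$. We call $\cI$ \emph{homogeneous} if the $r_i$ are all equal. A probability vector $p$ with positive entries determines the \emph{self-similar measure} $\mu=\sum_i p_i\,f_i\mu$, whose support is $A$. We write $h(p)=-\sum_i p_i\log p_i$, and $\cL$ for Lebesgue measure on $\R$.

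For a word $w\in\{1,\ldots,m\}^n$, let $f_w=f_{w_1}\circ\cdots\circ f_{w_n}$ and $r_w=r_{w_1}\cdots r_{w_n}$. Following \cite{Hochman}, put
\[
\Delta_n=\min\big\{|f_w(0)-f_{w'}(0)| : w\neq w'\in\{1,\ldots,m\}^n,\ r_w=r_{w'}\big\},
\]
with $\min\varnothing=\infty$. An \emph{exact overlap} occurs if $\Delta_n=0$ for some $n$.

\begin{defn}\label{def:sep}
The IFS $\cI$ is \emph{frequently exponentially separated} if there is $c\in(0,1)$ such that the set $\{j\in\N:\Delta_{2^j}\ge c^{2^j}\}$ has positive lower density.
\end{defn}

\subsection{Self-similar sets on the line}

Our main result is the following.

\begin{mainthm}\label{thm:A}
Let $\cI$ be a frequently exponentially separated IFS on $\R$ with similarity dimension $s>1$. Then its attractor has positive Lebesgue measure.
\end{mainthm}

\begin{rems}
\begin{enumerate}
\item The separation hypothesis holds if $\Delta_n\ge c^n$ for all $n$. This is the case when the $r_i,a_i$ are algebraic and there are no exact overlaps \cite{Hochman}. It also holds for many explicit transcendental parameters, as in Theorem \ref{thm:B} below.
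\item If $s=1$, the attractor has positive measure if and only if the open set condition holds \cite{Schief}. So Theorem \ref{thm:A} completes the classification of the frequently exponentially separated systems whose attractor has positive measure.
\item Hochman's condition asks only that the set in Definition \ref{def:sep} be infinite. We do not know whether this, or even the absence of exact overlaps, is enough in Theorem \ref{thm:A}. Our method also says nothing about interior points.
\end{enumerate}
\end{rems}

\subsection{Projections and arithmetic sums}

Let $P_u(x,y)=x+uy$. Shmerkin and Solomyak \cite[Theorem C]{ShSo} proved that if $F\subset\R^2$ is self-similar and $\hdim F>1$, then $\cL(P_uF)>0$ outside of a zero-dimensional set of $u$. For sets with sufficiently rich rotations, Jin and Sahlsten \cite{JS1,JS2} have recently obtained results valid in all directions. Without rotations, exceptional directions do occur. For rational data we can locate them.

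\begin{mainthm}\label{thm:B}
Let $F\subset\R^2$ be the attractor of finitely many maps $x\mapsto r_ix+a_i$ with $r_i\in\Q$, $0<|r_i|<1$ and $a_i\in\Q^2$, and suppose that $\hdim F>1$. Let $u$ be any irrational number that is not a Liouville number. Then $\cL(P_uF)>0$, and
\[
\hdim\big(F\cap P_u^{-1}(x)\big)=\hdim F-1\qquad\text{for $\cL$-almost all }x\in P_uF.
\]
\end{mainthm}

No separation is assumed for $F$. For example, let $A_1,A_2$ be Cantor sets defined by restricting the digits in a common integer base, with $\hdim A_1+\hdim A_2>1$. Then $A_1+uA_2$ has positive measure for $u=\pi$, $u=e$ and $u=\log 2$.

\subsection{Self-similar measures}

For measures, the following takes the place of absolute continuity. Let $\cD_N$ be the partition of $\R$ into half-open dyadic intervals of length $2^{-N}$, and let $\cD_N(x)$ be the one containing $x$.

\begin{defn}
Let $M$ be a power of $2$ and let $\e>0$. A measure $\sigma$ is \emph{$(M,\e)$-flat} on a half-open interval $I$ if, on dividing $I$ into $M$ equal half-open intervals, each of them, $I'$, satisfies
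\[
|M\sigma(I')-\sigma(I)|\le\e\,\sigma(I).
\]
\end{defn}

\begin{mainthm}\label{thm:C}
Let $\mu$ be the self-similar measure with weights $p$ of a homogeneous, frequently exponentially separated IFS with ratio $\lam$. Suppose that $h(p)>\log(1/|\lam|)$. Then for all $M$, $\e>0$ and $K>0$,
\[
\mu\{x:\mu\text{ is not $(M,\e)$-flat on }\cD_N(x)\}=O(N^{-K}).
\]
In particular, for $\mu$-almost all $x$, the normalized restrictions of $\mu$ to $\cD_N(x)$, rescaled to $[0,1)$, converge weakly to Lebesgue measure as $N\to\infty$.
\end{mainthm}

The equality $\hdim\mu=1$ gives such convergence only along a set of $N$ of density one. For us it is essential that no scale is omitted. On the other hand, Theorem \ref{thm:C} cannot be upgraded to absolute continuity.

\begin{mainthm}\label{thm:D}
Let $u=\sum_{l\ge0}288^{-2^l}$, and consider the $289$ maps
\[
x\mapsto\frac{x+i+uj}{288},\qquad i,j\in\{0,\ldots,16\}.
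\]
This IFS has similarity dimension larger than $1$ and satisfies $\Delta_n\ge c^n$ for some $c>0$ and all $n$, so its attractor has positive Lebesgue measure. All of its self-similar measures are singular.
\end{mainthm}

The singularity comes from large Fourier coefficients along a geometric sequence, as for Riesz products and as in \cite[Theorem 4.1]{NPS}.

\subsection{Strategy of proofs}

After passing to a homogeneous subsystem, we use the splitting of \cite{Shmerkin14,ShSo}. The attractor is a sum $A'+C$, where $C$ is built from every $L$-th digit and $A'$ from the other digits. In those papers the natural measure on $C$ supplies Fourier decay. Here the digits of $C$ are instead chosen adaptively, as a function of the point of $A'$. The steps are as follows.
\begin{enumerate}
\item By separation, a block of $k$ digits has entropy to spare at scales much finer than $\lam^k$. We show that at one such scale this entropy is present with probability close to $1$, and not only on average (Section \ref{sec:entropy}). The proof combines the Efron--Stein inequality with the observation that each digit can be revealed only once as the scale decreases. A similar combination appears in coding theory, under the name of area theorem \cite{RM}.
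\item To study $\mu$ at scale $2^{-N}$, we place about $\log N$ disjoint blocks, of geometrically growing lengths, so that they all act near that scale. This device is due to Varj\'u \cite{Varju}, and was developed into the variance summation method by Kittle and Kogler \cite{Kittle,KKac}. It gives a smoothing of size $N^{-c}$, where $c$ may be too small for absolute continuity. We ask only for a fixed amount of smoothing. Step (1) and a local limit theorem (Section \ref{sec:llt}) show that it fails with probability $O(N^{-K})$ for every $K$. This is Theorem \ref{thm:C}.
\item If $\nu$ is flat at all small scales around typical points, then the digits of $C$ can correct its small deviations from Lebesgue measure, one scale at a time. It follows that $\supp\nu+C$ has positive measure (Section \ref{sec:gap}). This is a measure-theoretic relative of Newhouse's gap lemma \cite{Newhouse}.
\end{enumerate}
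Apart from classical facts, the proofs are self-contained. In particular, they do not use an inverse theorem for entropy.

\section{Notation and preliminaries}

\subsection{Notation}

Logarithms are natural unless a base is shown. We write $Y=O(X)$ if $|Y|\le CX$ for a constant $C$. The Fourier transform of a measure is $\widehat\sigma(\xi)=\int e^{i\xi x}\,d\sigma(x)$. Note that the measures that are $(M,\e)$-flat on a given interval form a convex cone.

We use the Efron--Stein inequality in the following form \cite[Chapter 3]{BLM}. If $D$ is a square integrable function of independent variables $Z_j$, and $D^j$ is any function of the variables other than $Z_j$, then
\begin{equation}\label{eq:ES}
\Var D\le\sum_j\E|D-D^j|^2.
\end{equation}

\subsection{Homogeneous subsystems}

By a \emph{subsystem} of $\cI$ we mean an IFS consisting of maps $f_w$, where the words $w$ have a common length. Its attractor is contained in that of $\cI$.

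\begin{lemma}\label{lem:sub}
\begin{enumerate}[(i)]
\item A subsystem of a frequently exponentially separated IFS is frequently exponentially separated.
\item If $0<t<s$, there is a homogeneous subsystem with positive ratio and similarity dimension larger than $t$. The same holds for systems of homotheties of $\R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Appending the same letter to two words shows that $\Delta_{n+1}\le\Delta_n$. Suppose the words of the subsystem have length at most $2^l$. If $\Delta_{2^j}\ge c^{2^j}$ and $j\ge l$, then generation $k=2^{j-l}$ of the subsystem is $(c^{2^l})^k$-separated. This gives (i).

For (ii), note that $\sum_{|w|=n}|r_w|^t$ grows exponentially, while $r_w$ takes only $O(n^m)$ values. So for some $n$ and $r$, the set $\Lambda$ of words of length $n$ with $r_w=r$ satisfies $|\Lambda||r|^t>1$. The concatenations of two words from $\Lambda$ form the required subsystem.
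\end{proof}

\subsection{Splitting the digits}\label{subsec:split}

Let $\cI=(\lam x+a_i)_{i=1}^m$ with $\lam\in(0,1)$. Its self-similar measure with weights $p$ is the law of $\sum_{j\ge0}\lam^jY_j$, where the $Y_j$ are independent and equal to $a_i$ with probability $p_i$.

Given $L\in\N$ and a nonempty proper subset $S$ of the residues modulo $L$, let
\[
A_S=\Big\{\sum_{j\ge0,\ j\bmod L\in S}\lam^ja_{i_j}: i_j\in\{1,\ldots,m\}\Big\}.
\]
Then $A=A_S+A_{S^c}$. The set $A_S$ is the attractor of a homogeneous IFS with ratio $\lam^L$ and similarity dimension $s|S|/L$. Filling the positions outside of $S$ with a fixed digit shows that this IFS is conjugate, by a translation, to a subsystem of $\cI$. Hence it is frequently exponentially separated if $\cI$ is.

\section{Concentration of entropy increments}\label{sec:entropy}

\subsection{Sums of independent random variables}

Let $Z_1,\ldots,Z_k$ be independent real random variables, each taking at most $m$ values. Let $X=Z_1+\cdots+Z_k$, and let $\eta$ be its law. Let $\tau$ be uniform on $[0,1)$ and independent of the $Z_j$. For integers $t\ge0$, let $Q_t$ be the interval of the translated partition $\cD_t+\tau$ that contains $X$, and put
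\[
I_t=-\log\eta(Q_t),\qquad H_t=\E I_t.
\]
Thus $H_t$ is the averaged entropy at scale $2^{-t}$ used in \cite{Varju}. It is non-decreasing in $t$, and $H_{t+1}-H_t\le\log2$.

\begin{prop}\label{prop:conc}
Fix $n\in\N$ and let $D_t=I_{t+n}-I_t$. There are numbers $v_t\ge0$ with $\sum_{t\ge0}v_t\le8nk\sqrt m$ such that, for all $t\ge0$ and $a>0$,
\[
\PP\big(|D_t-\E D_t|\ge2a\big)\le\frac{v_t}{a^2}+\frac8a.
\]
\end{prop}

\begin{proof}
Let $U=(X-\tau)\bmod1$. This variable is uniform on $[0,1)$ and independent of the $Z_j$. Moreover $Q_t=X+J_t$, where $J_t=\cD_t(U)-U$ is an interval of length $2^{-t}$ that contains $0$ and depends only on $U$. We take $v_t=\E\Var(D_t\mid U)$.

We first bound $\sum_tv_t$. Let $\eta^j$ be the law of $X-Z_j$, and put
\[
I_t^j=-\log\eta^j(X-Z_j+J_t),\qquad D_t^j=I^j_{t+n}-I^j_t.
\]
These are functions of $U$ and of the $Z_i$ with $i\ne j$. For a value $z$ of $Z_j$, let
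\[
\pi_t(z)=\PP(Z_j=z\mid\tau,Q_t).
\]
This is a martingale in $t$. Since $\tau$ is independent of the $Z_i$, Bayes' formula gives $\pi_t(z)=\PP(Z_j=z)\,\eta^j(Q_t-z)/\eta(Q_t)$. Therefore
\[
D_t-D_t^j=\log\frac{\pi_{t+n}(Z_j)}{\pi_t(Z_j)},
\]
and conditioning on $(\tau,Q_{t+n})$ yields
\begin{equation}\label{eq:influence}
\E(D_t-D_t^j)^2=\sum_z\E\Big[\pi_{t+n}(z)\log^2\frac{\pi_{t+n}(z)}{\pi_t(z)}\Big].
\end{equation}
Terms with $\pi_{t+n}(z)=0$ are interpreted as zero.

For $0<x\le1$ and $0\le y\le1$ we have
\begin{equation}\label{eq:elem}
y\log^2(y/x)\le4\,\frac{(\sqrt y-\sqrt x)^2}{\sqrt x}.
\end{equation}
To see this, write $y=\zeta^2x$, so that the claim is $\sqrt x\,\zeta^2\log^2\zeta\le(\zeta-1)^2$. If $\zeta\le1$, use $\zeta|\log\zeta|\le1-\zeta$. If $\zeta\ge1$, use $\log\zeta\le(\zeta-1)/\sqrt\zeta$ and $\zeta\sqrt x\le1$.

Apply \eqref{eq:elem} with $x=\pi_t(z)$ and $y=\pi_{t+n}(z)$. By the martingale property, the expectation of $(\sqrt y-\sqrt x)^2/\sqrt x$ equals $2\E(\sqrt x-\sqrt y)$. So the bound for \eqref{eq:influence} telescopes:
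\[
\sum_{t\ge0}\E(D_t-D_t^j)^2\le8\sum_z\sum_{t\ge0}\E\big(\sqrt{\pi_t(z)}-\sqrt{\pi_{t+n}(z)}\big)\le8n\sqrt m.
\]
In the last step we used $\sum_z\sqrt{\pi_t(z)}\le\sqrt m$. Now \eqref{eq:ES}, applied conditionally on $U$, gives $\sum_tv_t\le8nk\sqrt m$.

It remains to control the dependence on $U$. Let $Q=\cD_t(X)$, and let $3Q$ be the union of $Q$ and its two neighbours. Then $Q_t\subset3Q$ and $\E[\eta(3Q)/\eta(Q)]\le3$. By Jensen's inequality, for every value of $U$,
\[
\E(I_t\mid U)\ge-\E\log\eta(Q)-\log3\ge H_t-\log6.
\]
The second inequality holds because each interval of $\cD_t$ meets at most two intervals of $\cD_t+\tau$. As $\E(I_t\mid U)$ has mean $H_t$, it follows that $\E|\E(I_t\mid U)-H_t|\le2\log6$. Hence $\E|\E(D_t\mid U)-\E D_t|\le4\log6<8$. The proposition follows from Chebyshev's inequality for $D_t-\E(D_t\mid U)$ and Markov's inequality for $\E(D_t\mid U)-\E D_t$.
\end{proof}

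\subsection{Blocks of digits}

\begin{defn}
A probability measure on $\R$ is \emph{$(R,\rho,\beta)$-spread} if it is supported in an interval of length $R$ and gives mass at most $\beta$ to every closed interval of length $\rho R$.
\end{defn}

Let $\mu$ be as in Theorem \ref{thm:C}, with $\lam>0$. Let $\mu_k$ be the law of $\sum_{j<k}\lam^jY_j$. Let $\cG$ be the set of powers of two $k$ such that $\Delta_k\ge c^k$, with $c$ as in Definition \ref{def:sep}.

\begin{prop}\label{prop:blocks}
There are $\delta>0$ and $B>1+\delta$ with the following property. For every $\beta\in(0,1)$ there is $\rho\in(0,1)$ such that, for all large $k\in\cG$, there is
\[
R_k\in[\lam^{Bk},\lam^{(1+\delta)k}]
\]
for which $\mu_k$ is a finite convex combination of probability measures, with total weight at least $1-\beta$ on $(R_k,\rho,\beta)$-spread ones.
\end{prop}

It is crucial that $\delta$ and $B$ do not depend on $\beta$.

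\begin{proof}
Write $\chi=\log(1/\lam)$. Choose $\delta>0$ with $\kappa:=h(p)-(1+2\delta)\chi>0$, and $B>1+\delta$ with $\lam^B<c$. Let $n$ be a large integer, and let $k\in\cG$ be large in terms of $n$. We apply Proposition \ref{prop:conc} with $\eta=\mu_k$.

Let $t_0$ and $t_1$ be the smallest and largest integers $t$ with $\lam^{Bk}\le2^{-t}\le\lam^{(1+\delta)k}$. Since $2^{-t_1}<c^k\le\Delta_k$, we have $H_{t_1}=kh(p)$. Since the $\mu_k$ are supported in a fixed bounded interval,
\[
H_{t_0+n}\le(t_0+n)\log2+O(1)\le(1+2\delta)\chi k.
\]
Therefore
\[
\sum_{t=t_0}^{t_1-1}\E D_t=\sum_{i=0}^{n-1}(H_{t_1+i}-H_{t_0+i})\ge n(H_{t_1}-H_{t_0+n})\ge\kappa nk.
\]
Let $\gamma=\kappa/(16\sqrt m)$. The sum of $\E D_t-\gamma v_t$ over the same range is at least $\kappa nk/2$, and it has $O(k)$ terms. So there is $t\in[t_0,t_1)$ with
\[
\E D_t-\gamma v_t\ge4c_1n,
\]
where $c_1>0$ is independent of $n$ and $k$. As $\E D_t\le n\log2$, this also gives $v_t=O(n)$. Proposition \ref{prop:conc} with $a=c_1n$ now shows that
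\[
\PP(D_t\le2c_1n)=O(1/n),
\]
with an implicit constant independent of $n$ and $k$.

Fix $n=n(\beta)$ so that this probability is at most $\beta/2$ and $e^{-2c_1n}\le\beta/4$. Call an interval of $\cD_{t+n}+\tau$ \emph{light} if its mass is at most $\beta/4$ times the mass of the interval of $\cD_t+\tau$ containing it. For some value of $\tau$, which we now fix, the intervals that are not light have total mass at most $\beta/2$.

Suppose that at least half of the mass of $Q\in\cD_t+\tau$ lies in light intervals, and that this mass is positive. Then the normalized restriction of $\mu_k$ to the light intervals in $Q$ gives mass at most $\beta/2$ to each interval of $\cD_{t+n}+\tau$. So it is $(2^{-t},2^{-n},\beta)$-spread. The mass not used by these measures is at most twice the mass of the intervals that are not light, hence at most $\beta$. We take $R_k=2^{-t}$ and $\rho=2^{-n}$.
\end{proof}

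\section{A local limit estimate for convolutions}\label{sec:llt}

We next show that a convolution of many spread measures is flat on unit intervals, outside of a set of very small mass. We use two kinds of factors. Narrow ones produce flatness, and wide ones make the tails small. The proof combines Cram\'er's change of measure with the Fourier-analytic proof of the local limit theorem \cite{Stone}.

\begin{prop}\label{prop:llt}
Given $M$ and $\e\in(0,1)$, there is $\alpha\in(0,1)$ such that the following holds for all $\rho\in(0,1)$, all $\beta\le1/16$ and all $W\ge W_0(M,\e,\rho)$. Let $\sigma$ be the convolution of $W$ measures that are $(\alpha,\rho,\beta)$-spread and $W$ measures that are $((\alpha\rho)^{-1},\rho,\beta)$-spread. Then there is an interval $J$ with
\[
\sigma(\R\setminus J)\le2(2\beta^{1/4})^W,
\]
such that $\sigma$ is $(M,\e)$-flat on every interval $[a,a+1)$ that meets $J$.
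\end{prop}

\begin{proof}
There are continuous integrable functions $\phi^-\le\one_{[0,1/M)}\le\phi^+$, with compactly supported Fourier transforms, whose integrals are within $\e/(10M)$ of $1/M$. One can take Selberg's functions \cite[Chapter 1]{Montgomery}. Choose $\alpha$ so small that both Fourier transforms vanish outside of $[-1/\alpha,1/\alpha]$, and $e^\alpha\le1+\e/8$.

For a compactly supported probability measure $\eta$, let $\eta_\vartheta$ be the probability measure proportional to $e^{\vartheta x}\,d\eta(x)$. This operation commutes with convolution. Let $x_\vartheta$ be the mean of $\sigma_\vartheta$, which is continuous and increasing in $\vartheta$. We take $J=[x_{-\alpha},x_\alpha]$.

\emph{The tails.} By Markov's inequality,
\[
\sigma(x_\alpha,\infty)\le e^{-\alpha x_\alpha}\int e^{\alpha x}\,d\sigma(x)=\prod_\eta\exp\Big(-\int g_\eta\log g_\eta\,d\eta\Big),
\]
where $\eta$ runs over the $2W$ factors and $g_\eta=d\eta_\alpha/d\eta$. Each integral on the right is nonnegative.

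Let $\eta$ be a wide factor, and write $g=g_\eta$. For any $T>0$ the set $\{T/e<g\le T\}$ is an interval of length $1/\alpha$, so it has $\eta$-mass at most $\beta$. Summing a geometric series, we get $\int_{\{g\le T\}}g\,d\eta\le2\beta T$. For $T=\beta^{-1/2}$ this is at most $1/2$. Hence
\[
\int g\log g\,d\eta\ge\tfrac14\log(1/\beta)-1/e,
\]
and $\sigma(x_\alpha,\infty)\le(2\beta^{1/4})^W$. The left tail is symmetric.

\emph{Flatness.} Let $I=[a,a+1)$ meet $J$, and choose $|\vartheta|\le\alpha$ with $x_\vartheta\in I$. Let $\eta$ be a narrow factor. Then $d\eta_\vartheta/d\eta\le3$, so $\eta_\vartheta$ gives mass at most $1/2$ to each interval of length $\rho\alpha$. If $Z,Z'$ are independent with law $\eta_\vartheta$, it follows that $\E(Z-Z')^2\ge2v$, where $v=\rho^2\alpha^2/16$. Since $|Z-Z'|\le\alpha$, for $|\xi|\le1/\alpha$ we have
\[
|\widehat{\eta_\vartheta}(\xi)|^2=\E\cos\big(\xi(Z-Z')\big)\le1-\tfrac23v\xi^2.
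\]
Thus $|\widehat{\sigma_\vartheta}(\xi)|\le e^{-vW\xi^2/3}$ in this range. The variance $\Sigma^2$ of $\sigma_\vartheta$ satisfies $vW\le\Sigma^2\le2W(\alpha\rho)^{-2}$. Consequently
\begin{equation}\label{eq:dom}
|\widehat{\sigma_\vartheta}(\xi/\Sigma)|\le e^{-c'\xi^2}\qquad\text{for }|\xi|\le\Sigma/\alpha,
\end{equation}
where $c'>0$ depends only on $\alpha$ and $\rho$.

All factors have diameter at most $(\alpha\rho)^{-1}$, and $\Sigma\to\infty$ as $W\to\infty$. By the central limit theorem,
\[
e^{-i\xi y/\Sigma}\,\widehat{\sigma_\vartheta}(\xi/\Sigma)\longrightarrow e^{-\xi^2/2}
\]
for each $\xi$. The convergence is uniform in the factors, in $\vartheta$, and in $y$ with $|y-x_\vartheta|\le1$. Fourier inversion and dominated convergence, using \eqref{eq:dom}, give
\[
\sqrt{2\pi}\,\Sigma\int\phi^\pm(x-y)\,d\sigma_\vartheta(x)\longrightarrow\int\phi^\pm\,d\cL,
\]
with the same uniformity.

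So if $W$ is large, each of the $M$ subintervals $I'$ of $I$ satisfies
\[
|\sqrt{2\pi}\,\Sigma M\sigma_\vartheta(I')-1|\le\e/8.
\]
On $I$, the density $d\sigma/d\sigma_\vartheta$ varies by a factor of at most $1+\e/8$. Hence the $\sigma$-masses of any two of these subintervals have ratio at most $1+\e$, which implies flatness.
\end{proof}

\section{A criterion for a sum set to have positive measure}\label{sec:gap}

The result of this section does not assume that $\nu$ is self-similar.

\begin{thm}\label{thm:gap}
Let $C$ be the attractor of a homogeneous IFS with ratio $\theta\in(0,1)$, and suppose that $C$ is not a single point. There are $M$ and $\e>0$, depending only on $\theta$, with the following property. Let $\nu$ be a compactly supported probability measure on $\R$. Suppose that for a set of $x$ of positive $\nu$-measure, $\nu$ is $(M,\e)$-flat on $\cD_N(x)$ for all large $N$. Then
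\[
\cL(\supp\nu+C)>0.
\]
\end{thm}

We will move a uniformly distributed point into $\supp\nu$, using the displacements provided by $C$. The next lemma is one step of this process.

Fix $c\in(0,1]$ and a power of two $M\ge80$, and put
\begin{equation}\label{eq:const}
\delta=\frac{c}{24M},\qquad\e=\frac{\delta}{2M}.
\end{equation}
Step functions are taken to be right-continuous, and the \emph{variation} of a step function is the sum of the absolute values of its jumps. A probability density on $[0,1)$ is \emph{admissible} if it is a step function of variation at most $\delta$ in $(0,1)$. Such a density is within $\delta$ of $1$ at every point. A density on another interval is admissible if it becomes so when that interval is rescaled to $[0,1)$.

\begin{lemma}\label{lem:step}
Let $I=[0,1)$, divided into equal intervals $I_1,\ldots,I_M$. Let $h,h'\in[c/M,1/M]$, and let $(q_i)$ be a probability vector with $|Mq_i-1|\le\e$ for all $i$. Let $y$ be a random point of $I$ with an admissible density $\psi$. Then, using additional randomness, one can construct a random point $y'\in I$ such that:
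\begin{enumerate}[(i)]
\item $y'-y\in\{0,\,h,\,-h',\,h-h'\}$;
\item $\PP(y'\in I_i)=q_i$ for all $i$;
\item conditionally on $y'\in I_i$, the point $y'$ has an admissible density on $I_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
All functions on $I$ are extended by zero to $\R$. Suppose that a random point has density $\varphi$ and that $0\le\Phi\le\varphi$. If a point at $x$ is moved to $x+h$ with probability $\Phi(x)/\varphi(x)$, the new density is $\varphi-\Phi+\Phi(\cdot-h)$. We make one such move to the right and then one to the left. The first move only serves to create a surplus on the right.

\emph{The first move.} Choose an integer $l$ with $lh\in[1/2,2/3]$, and let $J=[0,1-lh)$. Put
\[
\Phi=4\delta\sum_{n=0}^{l-1}\one_{J+nh}.
\]
This function vanishes outside of $I$, and on $I$ we have $\Phi\le4\delta M/c=1/6\le\psi$. The resulting density is
\[
\psi_1=\psi+b,\qquad b=4\delta(\one_{J+lh}-\one_J).
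\]
We have $\psi_1\ge1/2$ on $I$. Moreover,
\begin{equation}\label{eq:b}
\begin{aligned}
&b\le0\text{ on }[0,\tfrac12),&\qquad& b=-4\delta\text{ on }[0,\tfrac13),\\
&b\ge0\text{ on }[\tfrac12,1),&& b=4\delta\text{ on }[\tfrac23,1).
\end{aligned}
\end{equation}

\emph{The target density.} Let $g=\sum_iMq_i\one_{I_i}$. A move by $h'$ preserves the distribution modulo $h'$, so in general we cannot reach $g$ exactly. Let
\[
P(x)=\sum_{n\in\Z}(\psi_1-g)(x+nh').
\]
The variations on $\R$ of $\psi-\one_I$, $b$ and $g-\one_I$ are at most $3\delta$, $16\delta$ and $\delta$, respectively. So $P$ is an $h'$-periodic step function with variation at most $20\delta$ over a period. It has mean zero, and hence $|P|\le20\delta$.

Let $I_i'$ be the initial half-open subinterval of $I_i$ of length $h'$, and put
\[
\psi_2=g+\frac1M\,P\sum_{i=1}^M\one_{I_i'}.
\]
Then $\int_{I_i}\psi_2=q_i$, and the variation of $\psi_2$ inside $I_i$ is at most $40\delta/M$. After normalizing and rescaling, this variation is at most $40\delta/(M^2q_i)\le\delta$. Thus a point with density $\psi_2$ satisfies (ii) and (iii).

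Each $I_i'$ contains exactly one point of each residue class modulo $h'$, so
\begin{equation}\label{eq:period}
\sum_{n\in\Z}(\psi_1-\psi_2)(x+nh')=0\qquad\text{for all }x.
\end{equation}
We also have
\begin{equation}\label{eq:close}
|\psi_1-\psi_2-b|\le\delta+\e+20\delta/M\le2\delta.
\end{equation}

\emph{The second move.} Using \eqref{eq:period}, define
\[
\Phi'(x)=\sum_{n\ge0}(\psi_1-\psi_2)(x+nh')=-\sum_{n\ge1}(\psi_1-\psi_2)(x-nh').
\]
This function vanishes outside of $I$, and $\psi_2=\psi_1-\Phi'+\Phi'(\cdot+h')$. It remains to check that $0\le\Phi'\le\psi_1$ on $I$.

Each sum has at most $2M/c$ nonzero terms, and each term is at most $6\delta$ in absolute value. So $\Phi'\le1/2\le\psi_1$.

Let $x\in[1/2,1)$. Since $h'\le1/80$, at least half of the points $x+nh'$, $n\ge0$, that lie in $I$ belong to $[2/3,1)$. By \eqref{eq:b}, the average of $b$ over all these points is at least $2\delta$. By \eqref{eq:close}, $\Phi'(x)\ge0$. For $x\in[0,1/2)$ the same argument applies to the second sum, with $[0,1/3)$ in place of $[2/3,1)$.
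\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
After a translation, $C$ contains all the sums $d\sum_{n\ge0}\omega_n\theta^n$ with $\omega_n\in\{0,1\}$, for some $d>0$. Let $c=\theta^2$, let $M\ge\max(80,\theta^{-2})$ be a power of two, and let $\e$ be given by \eqref{eq:const}. We call the dyadic intervals of length $M^{-j}$ the \emph{cells of level $j$}. A cell is \emph{flat} if $\nu$ is $(M,\e)$-flat on it.

For large $j$, let $n_j\ge0$ be the integer with
\[
h_j:=d\theta^{n_j}\in(\theta M^{-j-1},M^{-j-1}],
\]
and let $h_j'=\theta h_j$. Both $h_j$ and $h_j'$ lie in $[cM^{-j-1},M^{-j-1}]$. Since $h_{j+1}<h_j'$, the indices $n_j$, $n_j+1$ are all distinct.

By hypothesis, there are a large $j_0$ and a cell $I_0$ of level $j_0$ such that the set
\[
G=\{x\in I_0:\text{all cells of level $\ge j_0$ containing $x$ are flat}\}
\]
has positive $\nu$-measure.

Let $y_{j_0}$ be uniform on $I_0$. We construct random points $y_j$ inductively, stopping as soon as the cell of level $j$ containing $y_j$ is not flat. Suppose that this cell $I$ is flat and that, conditionally on reaching it, $y_j$ has an admissible density on $I$. We rescale $I$ to $[0,1)$ and apply Lemma \ref{lem:step}, with the steps $h_j,h_j'$ and the weights $q_i=\nu(I_i)/\nu(I)$. This defines $y_{j+1}\in I$. By (iii), the induction can continue.

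By (ii), a cell $I\subset I_0$ is reached with probability $\nu(I)/\nu(I_0)$, provided that the larger cells between it and $I_0$ are flat. So the process never stops with probability $\nu(G)/\nu(I_0)>0$. In that event each $y_j$ lies in a cell of level $j$ with positive mass, and $y_j$ converges to a point $x\in\supp\nu$. By (i), there are $\omega_j,\omega_j'\in\{0,1\}$ such that
\[
y_{j_0}+\sum_{j\ge j_0}h_j=x+\sum_{j\ge j_0}\big((1-\omega_j)h_j+\omega_j'h_j'\big)\in\supp\nu+C.
\]
The left-hand side is uniformly distributed on a translate of $I_0$. Hence the compact set $\supp\nu+C$ has measure at least $\cL(I_0)\,\nu(G)/\nu(I_0)$.
\end{proof}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm:C}}

Replacing the IFS by its second iterate, we may assume that $\lam>0$. Fix $M$, $\e\in(0,1)$ and $K$. Let $\alpha$ be given by Proposition \ref{prop:llt}, and let $\delta,B$ be given by Proposition \ref{prop:blocks}. Let $\beta\le1/16$ be a small number, to be chosen below. Let $\rho_0$ be the corresponding constant of Proposition \ref{prop:blocks}, and put $\rho=\lam\rho_0$. Let $N$ be large, and define the real number $N'$ by $\lam^{N'}=2^{-N}$.

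\emph{Placing the blocks.} Let $R$ be one of the two numbers $\alpha$ and $(\alpha\rho)^{-1}$. For large $k\in\cG$, let $j$ be the integer with
\[
2^N\lam^jR_k\in(\lam R,R].
\]
We consider the block of positions $\{j,\ldots,j+k-1\}$. Since $\lam^{Bk}\le R_k\le\lam^{(1+\delta)k}$, there is $k_1$, independent of $N$, such that for $k\ge k_1$ this block is contained in the interval
\begin{equation}\label{eq:window}
(N'-2Bk,\ N'-\delta k/2).
\end{equation}
If also $2Bk\le N'$, the positions are nonnegative. In that case the variable
\begin{equation}\label{eq:block}
2^N\sum_{i=j}^{j+k-1}\lam^iY_i
\end{equation}
has the law $\mu_k$ scaled by $2^N\lam^j$. By Proposition \ref{prop:blocks}, this law is a convex combination with weight at least $1-\beta$ on $(R,\rho,\beta)$-spread measures.

The intervals \eqref{eq:window} are disjoint for values of $k$ whose ratios are at least $4B/\delta$. By the density assumption in Definition \ref{def:sep}, for all large $N$ we can find $4W$ such values in $\cG\cap[k_1,N'/(2B)]$, where
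\[
W=\lceil c_2\log N\rceil.
\]
The constant $c_2>0$ depends only on $B$, $\delta$ and the lower density, and not on $\beta$. We use $R=\alpha$ for $2W$ of these values, and $R=(\alpha\rho)^{-1}$ for the others.

\emph{Decomposing the measure.} Let $\widetilde\mu$ be $\mu$ scaled by $2^N$. Since the blocks are disjoint, $\widetilde\mu$ is the convolution of the $4W$ laws of the variables \eqref{eq:block} with one more probability measure. We expand each of these $4W$ laws as a convex combination, as above. The terms with fewer than $W$ spread factors of one of the two kinds have total weight at most $2\cdot4^W\beta^W$. Every other term is an average of translates of a measure $\sigma$ to which Proposition \ref{prop:llt} applies.

Each translate of $\sigma$ is again of this form. Restrict it to the union of those intervals of $\cD_0$ that meet the corresponding translate of $J$. The restriction is $(M,\e)$-flat on every interval of $\cD_0$, and the discarded mass is at most $2(2\beta^{1/4})^W$. Averaging and scaling back, we obtain a decomposition $\mu=\mu'+\mu''$ into nonnegative measures. Here $\mu'$ is $(M,\e)$-flat on every interval of $\cD_N$, and
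\[
\mu''(\R)\le2(4\beta)^W+2(2\beta^{1/4})^W.
\]
Since $c_2$ does not depend on $\beta$, we can fix $\beta$ so small that the right-hand side is $O(N^{-K})$.

If $I\in\cD_N$ satisfies $M\mu''(I)\le\e\mu(I)$, then $\mu$ is $(M,2\e)$-flat on $I$. The remaining intervals have total mass at most $M\e^{-1}\mu''(\R)=O(N^{-K})$. As $\e$ is arbitrary, this proves the first claim. The second one follows from the Borel--Cantelli lemma, applied with $K=2$ and a sequence of pairs $(M,\e)$ tending to $(\infty,0)$. \qed

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:sub}, we may assume that $\cI$ is homogeneous with ratio $\lam>0$. Choose $L$ with $s(L-1)/L>1$, and let $S$ consist of the nonzero residues modulo $L$. In the notation of Section \ref{subsec:split}, we have $A=A_S+C$ with $C=A_{\{0\}}$.

Let $\nu$ be the self-similar measure on $A_S$ with equal weights. Its IFS is frequently exponentially separated and has similarity dimension larger than $1$, so Theorem \ref{thm:C} applies to $\nu$. By the Borel--Cantelli lemma, for any $M$ and $\e$, and for $\nu$-almost all $x$, the measure $\nu$ is $(M,\e)$-flat on $\cD_N(x)$ for all large $N$. The translations of $\cI$ are distinct, so $C$ is not a single point. Theorem \ref{thm:gap} now gives $\cL(A)=\cL(\supp\nu+C)>0$.
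\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix $1<t<t'<\hdim F$. For arbitrarily small $r$, the set $F$ contains at least $r^{-t'}$ points at mutual distances at least $r$. Around each of them, choose a cylinder of $F$ whose diameter is comparable to $r$ and at most $r/3$. These cylinders are disjoint, and if $r$ is small they define an IFS of similarity dimension larger than $t$. By Lemma \ref{lem:sub}(ii), we obtain a homogeneous IFS $(\lam x+b_i)_{i=1}^m$ with rational coefficients, $\lam>0$ and similarity dimension $s'>t$. Its attractor $F'$ is contained in $F$, and its first level cylinders are disjoint.

The set $A=P_uF'$ is the attractor of $\cI=(\lam x+P_ub_i)_{i=1}^m$. Let $Q$ be a common denominator of $\lam$ and the coordinates of the $b_i$. For distinct words $w,w'$ of length $n$ we have
\[
f_w(0)-f_{w'}(0)=Q^{-n}(n_1+un_2),
\]
where $(n_1,n_2)\in\Z^2\setminus\{0\}$ and $n_2=O(Q^n)$. Since $u$ is irrational and not a Liouville number, $\Delta_n\ge c^n$ for some $c>0$. Theorem \ref{thm:A} gives $\cL(P_uF)\ge\cL(A)>0$.

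We turn to the fibres. The upper bound holds for almost all $x$ and any Borel set of dimension at least $1$ \cite[Corollary 7.10]{Falconer}. For the lower bound, choose $L$ and $S$ as in Section \ref{subsec:split} so that $\gamma:=s'|S|/L$ lies in $(t-1,s'-1)$. By Theorem \ref{thm:A}, $\cL(A_{S^c})>0$.

Let $\eta$ be the uniform product measure on the sequences $\omega$ of digits at positions in $S$ modulo $L$, and let $z(\omega)\in A_S$ be the corresponding sum. By Fubini's theorem,
\[
\int\eta\{\omega:x-z(\omega)\in A_{S^c}\}\,dx=\cL(A_{S^c})>0.
\]
So the integrand is positive on a Borel set $E_0$ of positive measure.

Each point of $F'$ determines a sequence $\omega$. Since the cylinders are disjoint, the sequences coming from a subset of $F'$ of diameter $r$ lie in a set of $\eta$-measure $O(r^\gamma)$. For $x\in E_0$, the sequences coming from $F'\cap P_u^{-1}(x)$ form a set of positive $\eta$-measure. Hence this fibre has dimension at least $\gamma>t-1$.

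The maps generating $F$ send fibres into fibres. Let $E$ be the union of the images of $E_0$ under all compositions of the projected maps. Then the fibres of $F$ over $E$ have dimension larger than $t-1$. Every small interval centred at a point of $P_uF$ contains one of these images, scaled by a factor comparable to the length of the interval. So $E$ has positive lower density at every point of $P_uF$, and $\cL(P_uF\setminus E)=0$ by the Lebesgue density theorem. We conclude by letting $t$ increase to $\hdim F$ along a sequence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}

Write $b=288$. The similarity dimension is $\log289/\log288>1$.

\emph{Separation.} Let $q_l=b^{2^l}$, and let $u_l$ be the partial sum of $u$ with denominator $q_l$. Then $q_l^{-2}\le u-u_l\le2q_l^{-2}$. Given a fraction $a/q$ with $q\ge1$, take the least $l$ with $q_l\ge4q$, so that $q_l\le bq^2$. Either $a/q=u_l$, or $|a/q-u_l|\ge(qq_l)^{-1}\ge4q_l^{-2}$. In both cases
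\[
|u-a/q|\ge q_l^{-2}\ge b^{-2}q^{-4}.
\]
So $u$ is irrational and not a Liouville number. As in the proof of Theorem \ref{thm:B}, it follows that $\Delta_n\ge c^n$.

\emph{Singularity.} Any self-similar measure $\mu$ of this IFS is the law of
\[
X=\sum_{n\ge1}b^{-n}(i_n+uj_n)\in[0,1],
\]
where the pairs $(i_n,j_n)$ are independent. Modulo $1$ we have $b^NX\equiv\sum_{n\ge1}\phi_{N,n}$, where
\[
\phi_{N,n}=\begin{cases}j_n\{b^{N-n}u\}&\text{if }n\le N,\\ b^{N-n}(i_n+uj_n)&\text{if }n>N,\end{cases}
\]
and $\{\cdot\}$ denotes the fractional part.

For an integer $k\ge0$, let $g(k)$ be the distance from $k$ to the least power of two larger than $k$. For $k<0$, let $g(k)=-k$. Then
\[
0\le\phi_{N,n}\le\ell(N-n),\qquad\text{where }\ell(k)=32\,b^{-g(k)}\le1/9.
\]
On the integers $k<N$, the function $g$ takes each positive value at most $\log_2N+3$ times. Hence
\begin{equation}\label{eq:ell}
\sum_{k<N}\ell(k)^2\le\frac{\log_2N+3}{80},\qquad\sum_{k<N}\ell(k)=O(\log(2N)).
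\end{equation}

If a random variable $\phi$ takes values in an interval of length $\ell\le1/9$, then $|\E e^{2\pi i\phi}|\ge\cos(\pi\ell)\ge e^{-\pi^2\ell^2}$. Since $\pi^2/(80\log2)<1/5$, independence and \eqref{eq:ell} show that
\[
z_N:=\E e^{2\pi ib^NX}\quad\text{satisfies}\quad|z_N|\ge c'N^{-1/5}
\]
for some $c'>0$. For $T\ge2$, let
\[
S_T(x)=\sum_{N=1}^T\frac{\overline{z_N}}{|z_N|}\,e^{2\pi ib^Nx}.
\]
Then $\E S_T(X)\ge c'T^{4/5}$. Changing the pair $(i_n,j_n)$ changes $S_T(X)$ by at most $2\pi\sum_{N\le T}\ell(N-n)$. This is $O(\log T)$ if $n\le T$, by \eqref{eq:ell}, and $O(b^{T-n})$ if $n>T$. By \eqref{eq:ES}, $\Var S_T(X)=O(T\log^2T)$.

On the other hand, $\int_0^1|S_T|^2\,d\cL=T$. So the sets $E_T=\{x\in[0,1]:|S_T(x)|\ge T^{2/3}\}$ satisfy $\mu(E_T)\to1$ and $\cL(E_T)\to0$. Therefore $\mu$ is singular. \qed

\end{document}
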